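\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\widetilde\varepsilon}
\newcommand{\tm}{\widetilde\mu}
\newcommand{\tL}{\widetilde L}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Second harmonic generation in anisotropic media]{Second harmonic generation determines smooth anisotropic electromagnetic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

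\begin{abstract}
We study Maxwell's equations with second harmonic generation in a lossless medium whose permittivity and permeability, at each of the two frequencies, are arbitrary smooth positive definite matrices. Under an explicit pointwise nondegeneracy condition on the quadratic susceptibility, small-amplitude measurements on any open part of the boundary, at one fundamental frequency, determine the domain, the four matrices and the full susceptibility tensor up to a single diffeomorphism. For nonmagnetic media they are determined exactly. The proof continues the data analytically in the amplitude of a pump wave until the equation for the fundamental wave becomes hyperbolic.
\end{abstract}

\section{Introduction}

Frequency doubling takes place in crystals without a center of symmetry. It is efficient when the fundamental wave and its second harmonic travel in phase, which is commonly arranged by balancing dispersion against birefringence \cite{Boyd}. The media of interest for second harmonic generation (SHG) therefore tend to have a permittivity that is matrix valued, depends on the frequency, and is not proportional to the permeability.

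Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. A \emph{medium} in $\Omega$ is a collection $\mathfrak m=(\e^\omega,\mu^\omega,\e^{2\omega},\mu^{2\omega},\chi)$ of four real symmetric positive definite matrices and a real tensor $\chi_{jkl}=\chi_{kjl}$, all smooth on $\overline\Omega$. Put
\[
\chi[f]_{jk}=\sum_l\chi_{jkl}f_l,\qquad \chi(a,b)_l=\sum_{j,k}\chi_{jkl}a_jb_k .
\]
For a fixed $\omega>0$, the fields at the frequencies $\omega$ and $2\omega$ satisfy
\begin{equation}\label{SHG}
\left\{\begin{aligned}
&\curl E^{k\omega}-ik\omega\mu^{k\omega}H^{k\omega}=0,\qquad k=1,2,\\
&\curl H^\omega+i\omega\e^\omega E^\omega+i\omega\chi[E^{2\omega}]\overline{E^\omega}=0,\\
&\curl H^{2\omega}+2i\omega\e^{2\omega}E^{2\omega}+i\omega\chi(E^\omega,E^\omega)=0 .
\end{aligned}\right.
\end{equation}
The same tensor appears in both nonlinear terms because of the permutation symmetry of lossless media. See \cite{Boyd,CHLV} for the modeling. We ask whether boundary measurements determine $\mathfrak m$.

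Assylbekov and Zhou \cite{AZ} proved uniqueness from full boundary data when $\e,\mu$ are scalar and the nonlinearity is described by one vector field. Lu \cite{Lu} recovered that vector field from partial data when $\e,\mu$ are constants. Kerr-type media are treated in \cite{AZK,Ca}. In these works the linear coefficients are either known or found by solving the linear inverse problem.

For scalar coefficients the linear problem was solved by Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. The anisotropic theorems of Kenig, Salo and Uhlmann \cite{KSU} at fixed frequency, and of Kurylev, Lassas and Somersalo \cite{KLS} in the time domain, require $\e$ and $\mu$ to be proportional, which excludes birefringence. For independent $\e$ and $\mu$, Holman and Torega \cite{HT} studied determination at the boundary. The smooth anisotropic Calder\'on problem was solved in the recent preprint \cite{OAI}, and Lin \cite{Lin} has built on that development to treat scalar quasilinear equations. Those results involve one metric, whereas the birefringent Maxwell system couples two.

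Here we recover all the coefficients of \eqref{SHG} without solving the linear inverse problem. As in the work of Kurylev, Lassas and Uhlmann \cite{KLU} on wave equations, the nonlinearity is what makes the linear coefficients accessible.

\subsection{Direct problem}
Write $\mathbf t(E)=\nu\times E|_{\p\Omega}$, where $\nu$ is the outer unit normal. We call $\mathfrak m$ \emph{nonresonant} if \eqref{SHG}, with $\chi$ replaced by $0$, has no nonzero solution with $\mathbf t(E^\omega)=\mathbf t(E^{2\omega})=0$. For fixed coefficients this excludes a discrete set of $\omega$. Let $\mathcal B$ be the space of tangential fields in $H^{3/2}(\p\Omega)$ with surface divergence in $H^{3/2}(\p\Omega)$. The following is the anisotropic version of \cite[Theorem 1]{AZ}.

\begin{theorem}\label{thm1}
Let $\mathfrak m$ be nonresonant. For all sufficiently small $(f,g)\in\mathcal B^2$, the system \eqref{SHG} has a unique small solution in $H^2(\Omega;\C^3)^4$ with $\mathbf t(E^\omega)=f$ and $\mathbf t(E^{2\omega})=g$. It depends smoothly on $(f,g)$ in the real sense.
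\end{theorem}

\subsection{Inverse problem}
For a nonempty open set $\Gamma\subset\p\Omega$, the \emph{local admittance map} is
\[
\Lambda^\Gamma_{\mathfrak m}(f,g)=\big(\mathbf t(H^\omega),\mathbf t(H^{2\omega})\big)\big|_\Gamma ,
\]
defined for tangential $f,g\in C_c^\infty(\Gamma)$ that are small in $\mathcal B$. An orientation preserving diffeomorphism $\Phi$ transports the fields as $1$-forms. It transports each of the four matrices $C$, and the tensor $\chi$, by
\[
(\Phi_*C)\circ\Phi=\frac{D\Phi\,C\,D\Phi^T}{\det D\Phi},\qquad
(\Phi_*\chi)_{jkl}\circ\Phi=\sum_{a,b,c}\frac{\p_a\Phi_j\,\p_b\Phi_k\,\p_c\Phi_l}{\det D\Phi}\,\chi_{abc}.
\]
If $\Phi$ is the identity on $\Gamma$, then $\mathfrak m$ and $\Phi_*\mathfrak m$ have the same local admittance map.

We call $x\in\overline\Omega$ \emph{nondegenerate} if, at $x$,
\begin{itemize}
\item[(N1)] $\chi[f]$ is not a multiple of $\e^\omega$ for any $f\in\R^3\setminus\{0\}$, and
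\item[(N2)] the matrices $(\e^\omega)^{-1}\chi[f]$, $f\in\R^3$, have no common eigenvector.
\end{itemize}
This is an open condition, invariant under changes of variables.

\begin{theorem}\label{thm2}
Let $\mathfrak m_j$ be nonresonant media in $\Omega_j$, $j=1,2$. Let $\Gamma$ be a nonempty open subset of both boundaries on which the outer normals agree. Assume that the set of nondegenerate points of $\mathfrak m_1$ is connected, is dense in $\overline\Omega_1$, and meets $\Gamma$. If
\[
\Lambda^\Gamma_{\mathfrak m_1}(f,g)=\Lambda^\Gamma_{\mathfrak m_2}(f,g)
\]
for all sufficiently small $(f,g)$, then there is a smooth diffeomorphism $\Phi:\overline\Omega_1\to\overline\Omega_2$ with $\Phi|_\Gamma=\mathrm{id}$ and $\mathfrak m_2=\Phi_*\mathfrak m_1$.
\end{theorem}

\begin{corollary}\label{cor}
If in addition $\mu_1^\omega$ and $\mu_2^\omega$ are scalar, as in nonmagnetic media, then $\Omega_1=\Omega_2$ and $\mathfrak m_1=\mathfrak m_2$.
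\end{corollary}

\begin{remark}
The hypothesis holds if all but finitely many points are nondegenerate. For example, suppose that in some frame, which may vary with $x$, we have $\chi_{jkl}=d(x)\neq0$ for distinct $j,k,l$ and $\chi_{jkl}=0$ otherwise. This is the form of $\chi$ in gallium arsenide and, with Kleinman symmetry, in KDP. Then $\chi[f]$ is nonzero and trace free for $f\ne0$, and $f\mapsto\chi[f]\theta=\chi[\theta]f$ has rank at least two for $\theta\neq0$. Hence every point is nondegenerate, \emph{whatever the four linear coefficients are}. They may pass in any smooth way between isotropic, uniaxial and biaxial behavior.

The theorem does not cover absorbing media or the case $\chi=0$. It also does not contain the result of \cite{AZ}, whose nonlinearity is not of the form \eqref{SHG}.
\end{remark}

The proof starts from the fact that a pure second harmonic wave $F$, called a \emph{pump}, solves \eqref{SHG} exactly. A weak real fundamental wave on top of the real pump $tF$ sees the permittivity $\e^\omega+t\chi[F]$. The data continue analytically from small $t$ to values arbitrarily close to real $t$ for which this matrix is indefinite. There the equation has real bicharacteristics, and Gaussian beams recover their scattering relation. We shape the pump so that the Hamiltonian has a saddle point. Its critical value is visible as the energy at which travel times become infinite, and its derivative with respect to the pump is a \emph{point value} of the pump inside the medium. These point values give $\Phi$ and the coefficients at $2\omega$. Short rays then give the remaining coefficients.

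Several ingredients come from elsewhere. Analytic continuation in a material parameter is classical in the theory of composites \cite{GP}. Hamiltonians of degree zero govern internal waves \cite{CS}. The passage from quasimodes to the scattering relation and to ray transforms follows Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU}. The analysis near the saddle is in the spirit of Conley \cite{Co}. Identifying points by the values of solutions is the Poisson embedding of Lassas, Liimatainen and Salo \cite{LLS}. Linearization at nonzero solutions and the prescription of jets by duality also appear in \cite{Lin}. We use no result from \cite{OAI}.

Section \ref{s2} proves Theorem \ref{thm1}. In Section \ref{s3} we linearize the admittance map at a pump and determine the medium to infinite order at the boundary. Theorem \ref{thm2} is proved in Section \ref{s4}.

\section{Well-posedness of the direct problem}\label{s2}

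From now on we write $\e,\mu$ for the coefficients at $\omega$ and $\te,\tm$ for those at $2\omega$, and set
\[
L=\curl\mu^{-1}\curl-\omega^2\e,\qquad \tL=\curl\tm^{-1}\curl-4\omega^2\te .
\]
The dot product and the pairing $\langle u,v\rangle=\int u\cdot v\,dx$ are bilinear. Inverses are taken with the boundary condition $\mathbf t(E)=0$. The \emph{Cauchy data} of a solution are $\mathbf t(E),\mathbf t(H)$. We recall the linear theory, which applies equally to $\tL$. See \cite{We} for the regularity in (a) and (b), and \cite{EY} for (c).

\begin{lemma}\label{lin}
Let $\e,\mu$ be smooth, real, symmetric and positive definite.
\begin{itemize}
\item[(a)] In the absence of resonance, the problem $LE=J$, $\mathbf t(E)=f$ has a unique solution, and $\|E\|_{H^2}+\|\curl E\|_{H^2}\le C(\|J\|_{H^2}+\|f\|_{\mathcal B})$. Smooth data give smooth solutions. The operator $L^{-1}:L^2\to H_0(\curl)$ is bounded and symmetric, and its kernel is smooth off the diagonal, up to the boundary.
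\item[(b)] Fields $E\in L^2$ with $\curl E,\dv\e E\in L^2$ and with either $\mathbf t(E)=0$ or $\nu\cdot\e E=0$ embed continuously in $H^1$, hence compactly in $L^2$.
\item[(c)] A solution of $LE=0$ in a connected open set is zero if it vanishes on an open subset, or has zero Cauchy data on a smooth open piece of the boundary.
\end{itemize}
\end{lemma}

\subsection*{Proof of Theorem \ref{thm1}}
Since $H^2(\Omega)$ is an algebra, Lemma \ref{lin}(a) turns the problem into an equation $\mathbf E=\mathbf E_0(f,g)+\mathcal Q(\mathbf E)$ for $\mathbf E=(E^\omega,E^{2\omega})\in H^2$. Here $\mathbf E_0$ is bounded and linear, and $\mathcal Q$ is a bounded real quadratic map. The implicit function theorem applies at the origin. The magnetic fields lie in $H^2$ by the same lemma. \qed

\section{Asymptotics of the admittance map}\label{s3}

\subsection{Linearization at a pump}
For real tangential $g\in C_c^\infty(\Gamma)$, the \emph{pump} $F^g$ is the real solution of $\tL F=0$, $\mathbf t(F)=g$. In particular $\dv\te F^g=0$. A subscript $j$ will refer to the medium $\mathfrak m_j$ of Theorem \ref{thm2}.

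\begin{proposition}\label{linz}
For every $g$, the pumps $F_1^g,F_2^g$ have the same Cauchy data on $\Gamma$. For small $g$, the linear media $(\e_j+\chi_j[F_j^g],\mu_j)$, $j=1,2$, have the same local admittance map at frequency $\omega$.
\end{proposition}

\begin{proof}
The solution of \eqref{SHG} with small data $(0,g)$ is $E^\omega=0$, $E^{2\omega}=F^g$. This gives the first claim. For real $f$, the solution with data $(sf,g)$ has $E^\omega=sE+O(s^2)$ as $s\to0$, where $LE=\omega^2\chi[F^g]\overline E$ and $\mathbf t(E)=f$. For small $g$ this problem is uniquely solvable. Hence $E$ is real and $(L-\omega^2\chi[F^g])E=0$. Differentiating the data in $s$ proves the second claim.
\end{proof}

\subsection{Properties of pumps}
Nondegeneracy will be used through the following lemma. Call $\xi\in\R^3$ \emph{regular} if $f\mapsto\chi[f]\xi$ is invertible. Equivalently, $\xi\mapsto\chi(\xi,\xi)$ has invertible differential at $\xi$.

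\begin{lemma}\label{alg}
Fix a nondegenerate point and $n\in\R^3\setminus\{0\}$.
\begin{itemize}
\item[(a)] There is $f_*$ such that the largest eigenvalue of $\e^{-1}\chi[f_*]$ is simple and nonzero, and its eigenvector $\theta$ is regular and not parallel to $n$.
\item[(b)] There are $f_0$ and a regular $\xi_0$ such that $A=\e+\chi[f_0]$ is invertible, $An\cdot n\ne0$, and $A\xi_0\cdot\xi_0=A\xi_0\cdot n=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\e=I$. By (N1), the space $\mathcal V$ spanned by $I$ and the $\chi[f]$ has dimension four. Its orthogonal complement $\mathcal V^\perp$ among symmetric matrices is a plane of trace free matrices. Call $\theta\neq 0$ \emph{bad} if $\mathcal V\theta\ne\R^3$. This means that $\mathcal V^\perp$ contains a nonzero symmetric product $\theta\odot v$.

The largest eigenvalue $s(f)$ of $\chi[f]$ is simple on a nonempty open set, since it is simple for at least one of $\pm f$ when $f\neq0$. By (N2), its unit eigenvector $\theta(f)$ is not constant on any open set. We claim that some $\theta(f)$ is not bad. If $\mathcal V^\perp$ contains an invertible matrix, there are only finitely many bad directions, and the claim follows.

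Otherwise $\mathcal V^\perp$ has a basis $C_i=a_i\odot b_i$, $i=1,2$, with $a_i\perp b_i$ and kernels $\R k_i$. Differentiating $\det(t_1C_1+t_2C_2)=0$ gives $C_2k_1\cdot k_1=C_1k_2\cdot k_2=0$. If $e=k_1\times k_2\ne0$, then $e$ is a factor of both $C_i$. Thus $\mathcal V^\perp=e\odot e^\perp$, and $e$ is a common eigenvector of $\mathcal V$, contrary to (N2). So the kernels share a unit vector $k$, and all bad vectors lie in $k^\perp$. For a unit vector $a\perp k$, the matrix $k\odot a$ belongs to $\mathcal V$ and has the simple top eigenvector $k+a\notin k^\perp$. This proves the claim.

The derivative of $\theta(f)$ in the direction $f'$ is $(s-\chi[f])^{-1}$ applied to the projection of $\chi[f']\theta$ on $\theta^\perp$. So $f\mapsto\theta(f)$ is a submersion to the sphere where $\theta(f)$ is not bad. Also $s$ cannot vanish on an open set of such $f$, because $\nabla s=\chi(\theta,\theta)$ and $\chi\neq0$. We can therefore choose $f_*$ with $s\ne0$, and with $\theta$ neither bad nor parallel to $n$. Since $\chi[f_*]\theta=s\theta$, the vector $\theta$ is regular.

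For (b), take $s'$ slightly less than $s$ and put $f_0=-f_*/s'$. The form $s'A=s'I-\chi[f_*]$ has signature $(+,+,-)$ and is positive on $n$. Hence the $A$-orthogonal complement of $n$ contains a null vector $\xi_0\neq 0$. As $s'\to s$, the null directions tend to $\pm\theta$, so $\xi_0$ is regular.
\end{proof}

We will sometimes \emph{attach a bump} to $\Omega$. In a chart where $\Omega=\{x_3>0\}$, this means adding $\{-\delta\psi(x')<x_3\le0\}$, with $0\le\psi\in C_c^\infty(\Gamma)$, and extending the coefficients smoothly. For small $\delta$ the enlarged medium is nonresonant, since it pulls back to a small perturbation of the original one. Solutions with data supported in the new part of the boundary restrict to solutions in $\Omega$ with data in $C_c^\infty(\Gamma)$.

Let $S$ be a point or a compact embedded arc, let $d$ be the distance to $S$, and let $m\ge0$. A smooth field $F$ is an \emph{$m$-solution on $S$} if
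\[
\dv\te F=O(d^m),\qquad \tL F=O(d^{m-1}),
\]
and, for an arc, $F$ vanishes near the endpoints. The displayed conditions are empty for $m=0$. For $m=1$ they say that $\dv\te F=0$ on $S$. \emph{Flat} means vanishing to infinite order.

\begin{lemma}\label{runge}
\begin{itemize}
\item[(a)] An $m$-solution can be modified by $O(d^{m+1})$, in any given neighborhood of its support, so that $\tL F$ is flat on $S$.
\item[(b)] Let $S\subset\Omega$ be a finite union of points and arcs. A distribution supported in $S$ that annihilates all pumps annihilates every $F$ for which $\tL F$ is flat on $S$.
\item[(c)] The $m$-jets of given real $m$-solutions at finitely many points of $\Omega\cup\Gamma$ are attained simultaneously by a pump.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Straighten $S$ and let $y$ be the transversal variables. Let $r$ and $R$ be the Taylor terms in $y$ of $\dv\te F$ and $\tL F$, of degrees $m$ and $m-1$. The identity $\dv\tL=-4\omega^2\dv\te$ gives $\dv_yR=0$. With the coefficients frozen on $S$, solve successively
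\[
\curl_yH=R,\quad\dv_y\tm H=0,\qquad\text{and}\qquad \curl_yV=\tm H,\quad\dv_y\te V=r
\]
in homogeneous polynomials. This is possible by the Poincar\'e lemma and the surjectivity of a Laplacian on polynomials. The solution can be taken linear in $(R,r)$ and smooth along $S$. Then $V$ has degree $m+1$, and $F-V$ is an $(m+1)$-solution. Iterate and apply Borel's lemma.

(b) Let $J$ be the distribution and $G=\tL^{-1}J$. By Green's formula, $G$ has zero Cauchy data on $\Gamma$. Since $\Omega\setminus S$ is connected, $G$ is supported in $S$. Hence $\langle J,F\rangle=\langle G,\tL F\rangle=0$ by \cite[Theorem 2.3.3]{Ho}.

(c) At interior points this follows from (a), (b) and finite dimensional duality. For points of $\Gamma$, first attach a bump over them.
\end{proof}

Next we show that a pointwise relation between pumps fixes the coefficients at $2\omega$.

\begin{lemma}\label{rigid}
Let $Z$ be a connected open subset of $\Omega_1$ or of $\Gamma$, and suppose $\mathfrak m_2$ has been pulled back to a neighborhood of $Z$. Write $\equiv$ for equality modulo functions flat on $Z$. If $F_2^g\equiv\mathsf TF_1^g$ for all $g$, with $\mathsf T$ a smooth invertible matrix, then there are constants $a,c$ with
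\[
\mathsf T\equiv aI,\qquad\te_2\equiv c\,\te_1,\qquad\tm_2^{-1}\equiv c\,\tm_1^{-1}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{runge}(c), the $1$-jets of the pumps $F_1^g$ fill the kernel of $\dv\te_1$. Their $2$-jets fill the common kernel of $\tL_1$, $\nabla\dv\te_1$ and $\dv\te_1$. These seven functionals are independent, by the proof of part (a). Locally, finitely many pumps therefore give smooth frames of these kernels. It follows that, as differential operators,
\[
\dv\te_2\mathsf T\equiv\alpha\dv\te_1,\qquad
\tL_2\mathsf T\equiv M\tL_1+(N\nabla+k)\dv\te_1,
\]
with a smooth scalar $\alpha$, matrices $M,N$ and vector $k$. The first identity gives $\te_2\mathsf T\equiv\alpha\te_1$ and then $\nabla\alpha\equiv0$. So we may take $\alpha\neq 0$ constant and $\mathsf T=\alpha\te_2^{-1}\te_1$.

Applying the principal symbol of the second identity to $\xi$ gives
\[
\xi\times\tm_2^{-1}(\xi\times\mathsf T\xi)\equiv(\te_1\xi\cdot\xi)N\xi .
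\]
At each point $\mathsf T$ has a $\te_1$-orthonormal eigenbasis, on which the left side vanishes. Thus $N\equiv0$. The scalar product with $\mathsf T\xi$ now gives $\xi\times\mathsf T\xi\equiv0$, so $\mathsf T\equiv aI$ for a function $a$.

Apply the second identity to gradients. The second order terms give
\[
\xi\times\tm_2^{-1}(\nabla a\times\xi)\equiv(\te_1\xi\cdot\xi)k .
\]
Scalar products with $\xi$ and then with $\nabla a$ give $k\equiv0$ and $\nabla a\equiv0$. The remaining terms give $M\te_1\equiv a\te_2$, that is, $M\equiv\alpha I$. Hence $\tL_2\equiv(\alpha/a)\tL_1$.
\end{proof}

\subsection{Determination at the boundary}
The next argument adapts the boundary determination of Lee and Uhlmann \cite{LU}; compare \cite{HT}. The pump serves to make the tangential forms of the permittivity and the permeability nonproportional.

\begin{proposition}\label{bdry}
Let $\Gamma_0\subset\Gamma$ be a small disc of nondegenerate points. After a local change of variables in the second medium that fixes $\Gamma_0$, all coefficients of the two media agree to infinite order on $\Gamma_0$.
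\end{proposition}

\begin{proof}
Use a chart in which both domains are $\{x_3>0\}$, and put $n=e_3$.

\emph{Step 1: algebra.} For a symmetric matrix $C=\left(\begin{smallmatrix}C'&m\\m^T&a\end{smallmatrix}\right)$ let $S_C=aC'-mm^T$. If $C>0$ and $\xi\neq0$ is real and tangential, put
\[
\rho_C=(S_C\xi\cdot\xi)^{1/2},\qquad\sigma_C=(\rho_C+im\cdot\xi)/a,\qquad\zeta_C=i\xi-\sigma_Cn .
\]
Then $C\zeta_C\cdot\zeta_C=0$, and
\begin{equation}\label{zeta}
C\zeta_C=\frac{iS_C\xi-\rho_C\,Cn}{a},\qquad
(C_1-C_2)\zeta_{C_1}\cdot\overline{\zeta_{C_2}}=(\sigma_{C_1}+\overline{\sigma_{C_2}})(\rho_{C_1}-\rho_{C_2}).
\end{equation}
The map $x\mapsto(x'-x_3m/a,\,x_3/a)$ takes $C$ to $\operatorname{diag}(S_C,1)$ on the boundary. For $l\ge1$, the map $x\mapsto x+x_3^{l+1}X(x')/(l+1)$ changes $C$ by $x_3^lC_X+O(x_3^{l+1})$, where
\[
C_X=X\otimes Cn+Cn\otimes X-X_3C .
\]
The matrices $C_X$ lie in the kernel of the differential of $C\mapsto S_C$. That kernel has dimension three, and $C_Xn=aX$, so they fill it. Differentiating \eqref{zeta}, we see that a real symmetric $\dot C$ satisfies
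\begin{equation}\label{gauge}
\dot C\zeta_C\cdot\overline{\zeta_C}=0\text{ for all }\xi\quad\Longrightarrow\quad\dot C=C_X\text{ for some }X .
\end{equation}

\emph{Step 2: boundary layers.} Let $A_j=\e_j+\chi_j[F_j^g]$ with $g$ small. The linear Maxwell system with coefficients $(A,\mu)$ has solutions modulo $O(h^\infty)$ of the form
\[
e^{i\xi\cdot x'/h}\sum_{l\ge0}h^l(E^l,H^l)(x',y),\qquad y=x_3/h,
\]
compactly supported in $x'$ and rapidly decreasing in $y$. The leading term can be \emph{electric}, $(\psi(x')\zeta_Ae^{-\sigma_Ay},0)$, or \emph{magnetic}, $(0,\psi(x')\zeta_\mu e^{-\sigma_\mu y})$.

To see this, adjoin the equations $\dv AE=\dv\mu H=0$ and put $D=(i\xi,\p_y)$. Each order prescribes $D\times E^l$, $D\cdot AE^l$, $D\times H^l$ and $D\cdot\mu H^l$, with the coefficients frozen at $x_3=0$. The prescribed curls are annihilated by $D\cdot{}$, by the divergence equations of the previous order. Since $\xi\ne0$, the curl equations can be solved algebraically. Adding a gradient, found from a scalar ordinary differential equation, corrects the divergence. In the magnetic case, $D\times E^1=i\omega\mu H^0$ and $D\cdot AE^1=0$.

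Take such solutions for the two media, with frequencies $\xi$ and $-\xi$. They differ from exact solutions by $O(h^\infty)$. Proposition \ref{linz} and Green's formula give
\begin{equation}\label{aless}
\int (A_1-A_2)E_1\cdot E_2-(\mu_1-\mu_2)H_1\cdot H_2\,dx=O(h^\infty).
\end{equation}
As $\psi$ is arbitrary, the leading term in $h$ vanishes at each $x'\in\Gamma_0$.

\emph{Step 3: induction.} Two magnetic solutions give $S_{\mu_1}=S_{\mu_2}$ on $\Gamma_0$. After a change of variables, the following therefore holds for $k=0$:
\begin{equation}\label{ind}
\mu_1-\mu_2=O(x_3^{k+1}),\qquad A_1-A_2=O(x_3^k)\quad\text{for all }g .
\end{equation}
Assume \eqref{ind}. For two magnetic solutions, the $\mu$ term of \eqref{aless} has order $h^{k+2}$ and the $A$ term is $O(h^{k+3})$. By \eqref{gauge}, a change of variables with $l=k+1$, independent of $g$, achieves $\mu_1-\mu_2=O(x_3^{k+2})$. It preserves \eqref{ind}.

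It remains to show that the coefficient $\dot A$ of $x_3^k$ in $A_1-A_2$ vanishes at a given $x'\in\Gamma_0$. For the matrix $A$ of Lemma \ref{alg}(b), $S_A$ is invertible and has a nonzero null vector. So the $f$ for which $S_{\e_1+\chi_1[f]}$ is a multiple of $S_\mu$ form a proper algebraic set. Now $F_1^g(x')$ takes all values, and $\dot A$ is affine in $g$. We may therefore assume that $S_{A_1}$ and $S_\mu$ are not proportional. Then
\begin{equation}\label{indep}
1,\ \rho_{A_1},\ \rho_\mu,\ \rho_{A_1}\rho_\mu\quad\text{are linearly independent over }\C(\xi).
\end{equation}
Take $E_1$ electric and $E_2$ magnetic. Write $E=\zeta_{A_1}e^{-\sigma_{A_1}y}$, and let $e$ be the profile $E_2^1$ with $\psi=1$. Then \eqref{aless} gives
\begin{equation}\label{mixed}
\int_0^\infty y^k\dot AE\cdot e\,dy=0,\qquad \overline D\times e=i\omega\mu\overline{\zeta_\mu}e^{-\overline{\sigma_\mu}y},\qquad\overline D\cdot A_2e=0 .
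\end{equation}

Suppose $k=0$. Two electric solutions give $S_{A_1}=S_{A_2}=:S$, with common root $\rho$. By a linear change of variables assume $\mu(x')=I$. Put $u_j=e^{-\sigma_{A_j}y}$. Since $u_1-u_2$ vanishes at $y=0$, integration by parts turns \eqref{mixed} into
\[
\int_0^\infty(A_1Du_1-A_2Du_2)\cdot e\,dy=0 .
\]
The first factor is annihilated by $D\cdot{}$ and has zero normal component at $y=0$, so it is orthogonal to $\overline D$-gradients. Modulo these, $e$ is a nonzero multiple of $\xi^\perp e^{-|\xi|y}$, where $\xi^\perp=n\times\xi$. Thus
\[
\frac{\xi^\perp\cdot A_j\zeta_{A_j}}{\sigma_{A_j}+|\xi|}=\frac{i\xi^\perp\cdot S\xi-\rho\,\xi^\perp\cdot m_j}{\rho+im_j\cdot\xi+a_j|\xi|}
\]
is independent of $j$. Cross multiply, and use \eqref{indep} to compare the coefficients of $|\xi|$ and $\rho|\xi|$. As $\xi^\perp\cdot S\xi\not\equiv0$, we get $a_1=a_2$ and $m_1=m_2$. Hence $\dot A=0$.

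Suppose $k\ge1$, and let $A=A_1(x')=A_2(x')$. Two electric solutions and \eqref{gauge} give $\dot A=A_X$. Taking the divergence of $(X\cdot E)Ae+(X\cdot e)AE-(AE\cdot e)X$, with the oscillating factors restored, yields
\[
\p_y(\dot AE\cdot e)=AE\cdot\big(X\times(\overline D\times e)\big).
\]
So $\dot AE\cdot e$ is $\det(X,A\zeta_A,\mu\overline{\zeta_\mu})$ times a nonzero decaying exponential, and \eqref{mixed} forces this determinant to vanish. By \eqref{zeta} and \eqref{indep},
\[
\det(X,S_A\xi,S_\mu\xi)=\det(X,S_A\xi,\mu n)=0\quad\text{for all }\xi .
\]
The first equation gives $X_3=0$ and the second gives $X\parallel\mu n$. Hence $X=0$, which completes the induction.

\emph{Step 4.} By Borel's lemma, one change of variables achieves \eqref{ind} for all $k$. Thus $\e_1\equiv\e_2$, $\mu_1\equiv\mu_2$ and $\chi_1[F_1^g]\equiv\chi_2[F_2^g]$ on $\Gamma_0$. By (N1) and Lemma \ref{runge}(c), the values $\chi_1[F_1^g]$ fill a three dimensional space at each point of $\Gamma_0$. So $f\mapsto\chi_2[f]$ is injective near $\Gamma_0$, and $F_2^g\equiv\mathsf TF_1^g$ with $\mathsf T$ smooth and invertible. Lemma \ref{rigid} applies, and equality of the Cauchy data of the pumps gives $a=c=1$. It follows that $\chi_1\equiv\chi_2$ as well.
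\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s4}

\subsection{The matched set}
In the coordinates of Proposition \ref{bdry}, attach the same thin bump to both media over $\Gamma_0$, and call its interior $W_0$. The enlarged media are smooth and nonresonant, and $W_0$ is connected and consists of nondegenerate points. Until Section \ref{end}, $\Omega_j$ denotes the enlarged domain, and $\Gamma$ a small disc in the new part of the boundary.

By Proposition \ref{linz}, a solution for the first medium can be replaced in the old domain by one for the second medium without creating jumps in the tangential fields. Hence the pumps agree in $W_0$. Put
\[
L_j(t)=L_j-\omega^2tB_j,\qquad B_j=\chi_j[F_j^g].
\]
For fixed $g$ and small real $t$, the same argument shows that the solutions of $L_j(t)E=0$ with common data supported in $\Gamma$ agree in $W_0$.

Call $x\in\Omega_1$ \emph{matched} if some orientation preserving diffeomorphism $\Phi$, from a neighborhood of $x$ into $\Omega_2$, carries $\mathfrak m_1$ to $\mathfrak m_2$ and satisfies
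\begin{equation}\label{match}
F_1^g=D\Phi^T(F_2^g\circ\Phi)\quad\text{for all }g .
\end{equation}
Values of pumps at distinct points are independent, by Lemma \ref{runge}(c). So these local maps fit together to form an injective map $\Phi$. Let $W$ be the component of the matched set that contains $W_0$, and identify $W$ with $\Phi(W)$.

For small real $t$, the solutions just mentioned agree in $W$ by unique continuation. Green's formula then shows that, for $J\in C_c^\infty(W)$, the fields $L_j(t)^{-1}J$ have the same Cauchy data on $\Gamma$. Using unique continuation again,
\begin{equation}\label{green}
\langle L_1(t)^{-1}J,J'\rangle=\langle L_2(t)^{-1}J,J'\rangle,\qquad J,J'\in C_c^\infty(W).
\end{equation}

\begin{lemma}\label{ext}
Every $x_0\in\overline W\cap\Omega_1$ has a neighborhood $U$ with an orientation preserving diffeomorphism into $\Omega_2$ that equals $\Phi$ on $U\cap W$.
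\end{lemma}

\begin{proof}
The map $\Phi$ is an isometry for the Riemannian metrics with inverses $\e_j/\det\e_j$. Let $W\ni x_k\to x_0$. Along a subsequence, $\Phi(x_k)\to y_0\in\overline\Omega_2$ and $D\Phi(x_k)\to R$ with $\det R>0$. Then $F_1^g(x_0)=R^TF_2^g(y_0)$ for all $g$. We cannot have $y_0\in\p\Omega_2\setminus\Gamma$, where all pumps are normal. Nor can $y_0$ lie in $\Gamma$, since then $x_k\in W_0$ would tend to $\Gamma$. So $y_0\in\Omega_2$, and it is unique by Lemma \ref{runge}(c).

The functions $h_j^g=\e_jF_j^g\cdot F_j^g/\det\e_j$ satisfy $h_1^g=h_2^g\circ\Phi$ in $W$. For $c\ne0$, the linear map
\begin{equation}\label{onto}
\R^{3\times3}\ni N\longmapsto(Nc,\ \te:N)\in\R^4
\end{equation}
is onto, because $\te$ does not have rank one. Apply this with $N_{kl}=\p_kF_l$. By Lemma \ref{runge}(c), three of the functions $h_2^g$ form a coordinate system $h_2$ at $y_0$. Then $h_2^{-1}\circ h_1$ is the required map, and its differential at $x_0$ is $R$.
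\end{proof}

The main part of the proof is the following continuation statement.

\begin{proposition}\label{local}
A nondegenerate point $x_0\in\Omega_1$ on the boundary of an open ball contained in $W$ is matched.
\end{proposition}

We prove it in Sections \ref{cont}--\ref{part2}. Take $x_0=0$, and let $\phi$ be a defining function of the ball, positive inside, with $n=\nabla\phi(0)$. Pull $\mathfrak m_2$ back to $U$ by Lemma \ref{ext}. The coefficients and pumps of the two media agree in $U\cap W$, hence to infinite order at $0$. We shrink $U$ when necessary.

\subsection{Continuation in the amplitude of the pump}\label{cont}

\begin{lemma}\label{res}
For each $g$ there is a countable set $\mathcal E\subset\R$ such that, for $t\in\R\setminus\mathcal E$ and all small $\eta>0$,
\[
\|L_j(t+i\eta)^{-1}\|_{L^2\to L^2}\le C/\eta,\qquad j=1,2,
\]
and \eqref{green} holds at $t+i\eta$.
\end{lemma}

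\begin{proof}
Drop $j$ and put $K=\omega^2L^{-1}B$, so that $L(t)=L(1-tK)$. Let $\Pi$ be the projection of $L^2$ onto $\nabla H_0^1$ that is orthogonal for the weight $\e$. Testing against gradients gives $\Pi L^{-1}=-\omega^{-2}\Pi\e^{-1}$. By Lemma \ref{lin}(b), $(1-\Pi)L^{-1}$ and $\curl L^{-1}$ are compact on $L^2$. Thus $K$ is a compact perturbation of $-\Pi\e^{-1}B$, which has real spectrum because $\Pi\e^{-1}B\Pi$ is self-adjoint. By analytic Fredholm theory, $L(t)^{-1}$ is meromorphic on the union of a disc about $0$ and the upper half plane, and $1-tK$ has index zero there. So \eqref{green} continues to this set, away from the poles.

Let $(\cdot,\cdot)$ be the Hermitian $L^2$ product, and put
\[
[E,E']=(\mu^{-1}\curl E,\curl E')-\omega^2(\e E,E')\quad\text{on }H_0(\curl).
\]
We claim that only countably many real $t$ admit $0\ne E_t\in\ker L(t)$. The vectors $E_t$ for distinct $t$ are $[\cdot,\cdot]$-orthogonal. By separability, all but countably many are limits of others, and so satisfy $[E_t,E_t]=0$. The closed span of those that do is $K$-invariant, and the form vanishes on it. On this span $\|\curl E\|$ is therefore an equivalent norm, so $K$ is compact there. The claim follows.

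Let $\mathcal E$ consist of $0$ and these values of $t$ for both media. Suppose that for some $t\notin\mathcal E$ there are $t_k=t+i\eta_k$, $\eta_k\downarrow0$, and $\|E_k\|=1$ with $L(t_k)E_k=J_k=o(\eta_k)$. Since $(BE_k,E_k)$ is real,
\[
\Im(t_k^{-1})\,[E_k,E_k]=\Im\big(t_k^{-1}(J_k,E_k)\big)=o(\eta_k).
\]
Hence $[E_k,E_k]\to0$, and $\|\curl E_k\|$ is bounded above and below. A subsequence of $\curl E_k=\curl L^{-1}(\omega^2t_kBE_k+J_k)$ converges strongly. A weak limit of $E_k$ is then a nonzero element of $\ker L(t)$, a contradiction. The resulting a priori estimate and the vanishing index give the bound.
\end{proof}

\subsection{Construction of Gaussian beams and an integral identity}\label{beams}
Fix $g$ and $t\in\R\setminus\mathcal E$. For either medium put
\[
A=\e+tB,\qquad p(x,\xi)=A\xi\cdot\xi,\qquad t_h=t+ih^3,\qquad A_h=\e+t_hB .
\]
Let $\gamma(\sigma)=(x(\sigma),\xi(\sigma))$ be a compact integral curve of the Hamilton field $H_p$ in $\{p=0\}$. Assume that it lies over $U$, that $\dot x\ne0$, and that its endpoints lie over $W$. We work in a thin tube about $x(\sigma)$. If the curve crosses itself, the tube is immersed and we add the contributions of its sheets.

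By \cite{Ra} there is a phase $\varphi$ with $\varphi=0$ and $\nabla\varphi=\xi$ on the curve, $\Im\varphi\ge cd^2$, and $p(x,\nabla\varphi)$ flat on the curve. A \emph{beam} is a function $e^{i\varphi/h}a$ with $a\sim\sum h^ka_k$ supported in the tube. It is $O(h^\infty)$ along any part of the curve where all $a_k$ are flat.

The operator $M=\curl\mu^{-1}\curl-\nabla\dv-\omega^2A_h$ has the positive definite principal symbol
\[
m(x,\xi)V=-\xi\times\mu^{-1}(\xi\times V)+(\xi\cdot V)\xi .
\]
Given a scalar beam $u$, repeated division by $m(x,\nabla\varphi)$ gives a vector beam $V$ with $MV=\omega^2A_h\nabla u$. In the rest of this subsection, equalities are modulo $O(h^\infty)$. Define
\[
E=\nabla u+V,\qquad w=\dv V,\qquad Pu=\dv A_h\nabla u+\dv A_hV .
\]
Since $M$ is symmetric, $P$ is symmetric on compactly supported beams. The term $\dv A_hV$ is a beam whose leading amplitude on the curve is
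\begin{equation}\label{lower}
-\omega^2(m^{-1}A\xi\cdot A\xi)\,a_0 .
\end{equation}
Direct substitution, followed by taking the divergence, gives
\begin{equation}\label{reduce}
L(t_h)E=\nabla w,\qquad\Delta w=-\omega^2Pu .
\end{equation}

On beams, $P$ differs from $\dv A\nabla$ by terms of order $h^0$. So the usual transport equations can be solved successively, to infinite order on the curve, to give $Pu=0$ with $a_0\ne0$. Conservation of the current $\Im(\overline uA\nabla u)$ to leading order shows that
\begin{equation}\label{conc}
h^{-1}|a_0|^2e^{-2\Im\varphi/h}\,dx\longrightarrow C\,d\sigma,\qquad C>0\text{ constant}.
\end{equation}
There is also such a beam along $(x,-\xi)$, with phase $-\overline\varphi$ and leading amplitude $\overline{a_0}$. We call it the \emph{opposite} beam.

Now multiply $u$ by a cutoff $\psi(\sigma)$ that vanishes near the endpoints and equals $1$ outside short end intervals over $W$, and recompute $V$. Away from these intervals $Pu$ is negligible. So is $w$, by \eqref{reduce} and $\nabla\varphi\cdot\nabla\varphi\ne0$. Hence $L(t_h)E=J$, where $J\in C_c^\infty(W)$ is polynomially bounded in $h^{-1}$.

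Let $u_1,u_2$ be any such cut off beams for the two media. Lemma \ref{res} gives $E_j=L_j(t_h)^{-1}J_j$. By \eqref{green} and symmetry, $\langle J_1,E_2\rangle=\langle E_1,J_2\rangle$. By \eqref{reduce},
\[
\langle J_1,E_2\rangle=\omega^2\langle P_1u_1,u_2\rangle-\langle w_1,w_2\rangle ,
\]
and likewise with the indices exchanged. We obtain the integral identity
\begin{equation}\label{key}
\langle P_1u_1,u_2\rangle-\langle u_1,P_2u_2\rangle=O(h^\infty).
\end{equation}

\subsection{The scattering relation}
To treat all $t$ together, we use the Hamiltonians of degree zero
\[
b_j^g(x,\xi)=c_j(x,\xi)\cdot F_j^g(x),\qquad c_j(x,\xi)=\frac{\chi_j(\xi,\xi)}{\e_j\xi\cdot\xi}.
\]
They are linear in $g$, and $p_j=(\e_j\xi\cdot\xi)(1+tb_j^g)$. So the integral curves of $H_{b_j}$ with energy $b_j=s\ne0$, which we call \emph{rays}, are reparametrized null bicharacteristics for $t=-1/s$.

Let $\mathcal O\subset T^*U\setminus0$ be an open conic set. Assume that, for the given $g$ and nearby ones, each set $\{\p_\xi b_j=0\}\cap\mathcal O$ is empty or a submanifold of codimension two. Nearness of boundary values is meant in $C^N$, with $N$ large. Let $\ell$ be smooth and homogeneous of degree zero in $\mathcal O$, and let $\rho>0$.

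Consider a point $z\in\{\ell=-\rho\}$ over $W$ with $b_1(z)=b_2(z)\ne0$. We call $z$ \emph{returning} if, for $j=1,2$, the ray $\gamma_j$ from $z$ stays in $\mathcal O$, with $H_{b_j}\ell>0$, until it reaches $\{\ell=\rho\}$ at a time $T_j$ and at a point over $W$. This is an open condition on $(z,g)$. The exit points and times depend smoothly on $(z,g)$.

\begin{lemma}\label{lens}
For returning $z$ we have $\gamma_1(T_1)=\gamma_2(T_2)$, $T_1=T_2$, and
\begin{equation}\label{xray}
\int_0^{T_1}b_1^{g'}(\gamma_1(T))\,dT=\int_0^{T_2}b_2^{g'}(\gamma_2(T))\,dT\quad\text{for all }g' .
\end{equation}
\end{lemma}

\begin{proof}
Since $H_{b_j}\ell\ne0$, the energy has nonzero differential on $\{\ell=-\rho\}$. The initial points whose rays meet $\{\p_\xi b_j=0\}$ form a null set, by a dimension count. By continuity it suffices to prove the first claim when $t=-1/b_1(z)\notin\mathcal E$ and $\dot x\ne0$ on both rays.

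Suppose the exit points differ. As $\ell$ increases along the rays, each ray is injective and neither exit point lies on the other ray. Take a beam $u_1$ along $\gamma_1$ and an opposite beam $u_2$ along $\gamma_2$. Build them from the same $\varphi$, $a_0$ and $\psi$ on the common initial segment. If the end intervals are short, nonstationary phase \cite[Theorem 7.7.1]{Ho} shows that only this segment contributes to \eqref{key}. There the leading terms of $P_1u_1$ and $P_2u_2$ are $ih^{-1}\dot\psi a_0e^{i\varphi/h}$ and its complex conjugate. By \eqref{conc}, the left side of \eqref{key} tends to $2iC\int\psi\dot\psi\,d\sigma=\pm iC\ne0$. This contradiction proves the first claim.

Now take a family of rays $(x,\xi)$ of $b^{g+\tau g'}$, with energies $s(\tau)$. Homogeneity gives $\xi\cdot\dot x=0$, and therefore
\[
\frac d{dT}(\xi\cdot\p_\tau x)=-b_x\cdot\p_\tau x-b_\xi\cdot\p_\tau\xi=b^{g'}-s'(\tau).
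\]
Varying the exit time contributes nothing to $\xi\cdot dx$. Hence
\[
\Big[\xi\cdot\frac{dx}{d\tau}\Big]_{\rm entry}^{\rm exit}=\int_0^{T_j}b_j^{g'}\,dT-T_j\,s'(\tau).
\]
The left side and $s'(\tau)$ are the same for both media. Taking $g'=0$ and varying $z$ with $s'\ne0$ gives $T_1=T_2$. Fixing $z$ then gives \eqref{xray}.
\end{proof}

\subsection{Proof of Proposition \ref{local}, Part I: the second harmonic}

\emph{Step 1: a pump with a saddle.} Take $f_*$ and $\theta$ from Lemma \ref{alg}(a), with eigenvalue $s_0\ne0$. Choose linear coordinates in which the covector $\theta$ is $e_3$. Near it write $\xi=\xi_3(\zeta,1)$ with $\xi_3>0$, and regard $b$ as a function of $z=(x,\zeta)\in\R^5$. The field $X=\xi_3H_b$ is
\begin{equation}\label{flow}
Xx'=b_\zeta,\quad Xx_3=-\zeta\cdot b_\zeta,\quad X\zeta=-b_{x'}+\zeta b_{x_3},\qquad X\log\xi_3=-b_{x_3}.
\end{equation}
The first three equations define a vector field on $\R^5$.

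If $F_1(0)=f_*$, then $b=b_1$ satisfies $b_\zeta(0)=0$ and $b_{\zeta\zeta}(0)<0$. By a linear change of $x'$ we arrange $b_{\zeta\zeta}(0)=-I$ and $n_1>0$, using $n\nparallel\theta$. The vector $c=c_1(0,\theta)$ is nonzero. By \eqref{onto} and Lemma \ref{runge}(c), we can choose the pump so that also $b_x(0)=0$.

Choose $k>0$ so that $Q=\frac12(kx_1^2-x_2^2-x_3^2)$ is harmonic for $\dv\te_1(0)\nabla$. A directional derivative maps harmonic cubics onto harmonic quadratics, so $Q=c\cdot\nabla Q_3$ for a harmonic cubic $Q_3$. The field $\nabla Q_3$ is a $2$-solution at $0$. Add $R^2$ times a pump with this $2$-jet. The quadratic part of $b$ becomes
\[
-\tfrac12|\zeta|^2+R^2Q(x)+\zeta\cdot C_0x+Q_0(x),
\]
with $C_0,Q_0$ independent of $R$. In the variables $(y,\zeta)$, $y=Rx$, this tends to $-\frac12|\zeta|^2+Q(y)$ as $R\to\infty$. The linearization of $X/R$ tends to
\[
\dot y'=-\zeta,\qquad\dot y_3=0,\qquad\dot\zeta_1=-ky_1,\qquad\dot\zeta_2=y_2 .
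\]
Its eigenvalues are $\pm\sqrt k$, $\pm i$ and $0$. The first two have eigenvectors $y=e_1$, $\zeta=(\mp\sqrt k,0)$.

Fix a large $R$, and let $g_0$ be the boundary value of this pump. The Hessian $b''(0)$ has one positive and four negative eigenvalues. The matrix $DX(0)$ is skew for $b''(0)$, since $Xb=0$. It has simple real eigenvalues $\pm\kappa$, $\kappa>0$, with null eigenvectors $e_\pm$. We can normalize these so that $b''(e_+,e_-)=1$ and the $x$-components of \emph{both} have positive product with $n$.

The $b''$-orthogonal complement of $e_\pm$ is invariant, and $b''$ is negative definite on it. Write $z=ue_++ve_-+w$ with $w$ in this complement. With a suitable Euclidean norm,
\[
b=s_0+uv-|w|^2+O(|z|^3),\qquad Xu=\kappa u+O(|z|^2),\qquad Xv=-\kappa v+O(|z|^2).
\]
These expansions hold for both $b_j^{g_0}$, which agree to infinite order at $0$.

\emph{Step 2: rays above the critical energy return.} For $g$ near $g_0$, the function $b_j^g$ has a unique critical point $z_j(g)$ near $0$. Let $s_j(g)$ be the critical value. Fix a small $\delta>0$, then a small $\rho>0$, and then take $g$ so near $g_0$ that $|z_j(g)|<\delta\rho$. Write $z-z_j(g)=(\hat u,\hat v,\hat w)$ and $r=|z-z_j(g)|$. With these choices we have, for $r\le10\rho$,
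\[
b_j-s_j=\hat u\hat v-|\hat w|^2+O(\delta r^2),\qquad X\hat u=\kappa\hat u+O(\delta r),\qquad X\hat v=-\kappa\hat v+O(\delta r).
\]
In this region $b_{\zeta\zeta}$ is invertible, so $\{\p_\xi b_j=0\}$ has codimension two. Put $\ell=u-v$, and consider an initial point with
\begin{equation}\label{start}
\ell=-\rho,\qquad|z-\rho e_-|<\delta\rho,\qquad b_j(z)>s_j(g).
\end{equation}
Along its ray, $r$ is bounded below and $|\hat w|^2\le\hat u\hat v+O(\delta r^2)$. Hence $r\le2|\hat u+\hat v|$, and $\hat u+\hat v$ keeps its initial positive sign. Therefore
\[
X\ell\ge\kappa r/4>0,\qquad \frac{d(\hat u\hat v)}{d\ell}=O(\delta r).
\]
As long as $\ell\le\rho$ and $r\le10\rho$, it follows that $\hat u\hat v=O(\delta\rho^2)$ and $|\hat w|^2=O(\delta\rho^2)$. These bounds imply $r\le2\rho$. So the ray stays in the region and reaches $\ell=\rho$ in finite time, at a point $\rho(e_++O(\sqrt\delta))$. For small $\delta$ and $\rho$, both ends lie over the ball $\{\phi>0\}\subset W$.

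\emph{Step 3: the critical values agree.} The critical point $z_1(g)$ has a one dimensional strong stable manifold, depending continuously on $g$ and tangent to $e_-$ when $g=g_0$. For $\rho$ small and $g$ near $g_0$, it meets $\{\ell=-\rho\}$ at a point $z^s$ with $|z^s-\rho e_-|<\delta\rho$. The energy of $z^s$ is $s_1(g)$. Its $X$-trajectory converges exponentially to $z_1(g)$, where $b_{x_3}=0$. By \eqref{flow}, $\xi_3$ tends to a positive limit. So this ray remains in $\{\ell<\rho\}$ for all times $T\ge0$.

Suppose $s_1(g)>s_2(g)$. Choose points $z\to z^s$ in $\{\ell=-\rho\}$ with $\xi_3=1$ and energy greater than $s_1(g)$. This is possible because $db\ne0$ on this hypersurface near $\rho e_-$. By Step 2 these points are returning, and by continuous dependence $T_1(z)\to\infty$. But $z^s$ itself satisfies \eqref{start} for $j=2$, so $T_2(z)$ stays bounded. This contradicts Lemma \ref{lens}. The same argument applies with the media exchanged. Hence
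\[
s_1(g)=s_2(g)\quad\text{for all }g\text{ near }g_0 .
\]
Differentiating in the direction $g'$ gives the pointwise identity
\begin{equation}\label{point}
b_1^{g'}(z_1(g))=b_2^{g'}(z_2(g))\quad\text{for all }g' .
\end{equation}

\emph{Step 4: the change of variables.} The derivative of $z_1$ at $g_0$ is $g'\mapsto-b''(0)^{-1}\nabla_zb_1^{g'}(0)$. It is onto $\R^5$. Indeed, regularity of $\theta$ lets us prescribe $\p_\zeta b_1^{g'}(0)$ through $F_1^{g'}(0)$, and \eqref{onto} lets us prescribe $\p_xb_1^{g'}(0)$ through $\nabla F_1^{g'}(0)$. Restricting \eqref{point} to a five dimensional family of $g$, we obtain a smooth map $\Theta$ near $0$ with $\Theta(0)=0$ and
\[
b_1^g=b_2^g\circ\Theta\quad\text{for all }g .
\]

Fix $x$, and let $y(x,\zeta)$ be the base point of $\Theta(x,\zeta)$. The functionals $g\mapsto b_1^g(x,\zeta)$ lie in a three dimensional space. Each equals $g\mapsto c_2\cdot F_2^g(y(x,\zeta))$ with $c_2\ne0$. Such functionals at distinct points $y$ are independent. So $y(x,\cdot)$ takes at most three values, and by continuity it is a constant $\Psi(x)$.

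The same independence shows that $\Psi$ is the identity on $U\cap W$. In particular $D\Psi(0)=I$. Pull $\mathfrak m_2$ back by $\Psi$. The vectors $c_1(x,\zeta)$ span $\R^3$, as $\theta$ is regular. Thus $F_1^g$ is a smooth matrix times $F_2^g$, and this matrix is invertible because $F_1^g(x)$ is arbitrary. Lemma \ref{rigid} applies, with $a=c=1$ because the media agree in $U\cap W$. We have proved
\begin{equation}\label{half}
F_1^g=F_2^g,\qquad\te_1=\te_2,\qquad\tm_1=\tm_2\qquad\text{in }U .
\end{equation}

\subsection{Proof of Proposition \ref{local}, Part II: the fundamental frequency}\label{part2}
By \eqref{half}, we may write $F^g$ and $\te$ without subscripts in $U$.

\emph{Step 1: short rays.} Take $f_0,\xi_0,A$ from Lemma \ref{alg}(b), a pump with $F(0)=f_0$, and $t=1$. At $(0,\xi_0)$ we have $p_1=H_{p_1}\phi=0$ and $\dot x=2A\xi_0\ne0$. The number $H_{p_1}^2\phi$ is an affine function of $N=(\p_kF_l(0))$, with linear part
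\[
4A\xi_0\cdot N\chi_1(\xi_0,n)-2An\cdot N\chi_1(\xi_0,\xi_0).
\]
This is the pairing of $N$ with a nonzero matrix of rank at most two, so it is independent of $\te:N$. We can therefore choose the pump with $H_{p_1}^2\phi>0$.

A short piece of the ray through $(0,\xi_0)$ then lies over the closed ball, with ends over $W$. It is a ray of both media. It is returning for a suitable linear function $\ell(x)$ and a small $\rho$. Returning is an open condition, so we obtain the following. For every $(x,f,\xi)$ near $(0,f_0,\xi_0)$ with $(\e_1+\chi_1[f])\xi\cdot\xi=0$ at $x$, there is a pump with $F(x)=f$ for which $(x,\xi)$ lies in the interior of a returning ray $\gamma_1$. Both $\gamma_1$ and its partner $\gamma_2$ project to embedded arcs.

\emph{Step 2: the principal parts.} The first arc is contained in the second. Otherwise, take a cutoff $0\leq\psi\not\equiv0$ near a point of the first arc that is not on the second. By Lemma \ref{runge}(a), there is a field $F'$ supported near that point, equal to $\psi F$ on the arc, with $\tL F'$ flat on the arc. By Lemma \ref{runge}(b), \eqref{xray} holds with $F'$ in place of $F^{g'}$. Its left side is $-\int\psi\,dT\ne0$ and its right side is zero, a contradiction.

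Put $A_j=\e_j+\chi_j[f]$ at $x$. The arcs have the same tangent, so $A_1\xi$ is parallel to $A_2\xi'$ for some $A_2$-null $\xi'$. Thus $A_1A_2^{-1}A_1\xi\cdot\xi=0$ on an open piece of the null cone of $A_1$. This forces $A_2$ to be a multiple of $A_1$. The linear maps $(\tau,f)\mapsto\tau\e_j+\chi_j[f]$ are therefore pointwise proportional on an open set. The first is injective by (N1), so the factor does not depend on $(\tau,f)$. Consequently
\[
\e_2=\beta^2\e_1,\qquad\chi_2=\beta^2\chi_1\qquad\text{in }U,
\]
with $\beta>0$ smooth and $\beta=1$ in $U\cap W$. The two media now have the same rays. Write $\e,\chi,A,p$ for the objects of the first medium.

\emph{Step 3: a ray transform.} Along a returning ray with $t\notin\mathcal E$, take a beam $u_1$, and a beam $u_2$ with phase $-\overline\varphi$ and leading amplitude $\beta^{-1}\overline{a_0}$. This amplitude solves the first transport equation because
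\[
\dv\big(\beta^2A\nabla(\beta^{-1}u)\big)=\beta\dv A\nabla u-u\dv A\nabla\beta .
\]
The terms $P_ju_j$ are negligible outside $W$, and $\beta=1$ in $W$. So \eqref{key} and the symmetry of $P_2$ give
\[
\big\langle\beta P_1u_1-P_2(\beta^{-1}u_1),u_2\big\rangle=O(h^\infty).
\]
Divide by $h$ and use \eqref{lower} and \eqref{conc}. We get
\begin{equation}\label{q}
\int_\gamma q\,d\sigma=0,\qquad q=\beta^{-1}\dv A\nabla\beta+\omega^2(\beta^2m_2^{-1}-m_1^{-1})A\xi\cdot A\xi .
\end{equation}
Here $\sigma$ is the parameter of $H_p$, and $q$ has degree zero in $\xi$. By continuity in the initial point, \eqref{q} also holds for $t\in\mathcal E$.

\emph{Step 4: localization.} Fix one of the rays of Step 1, with pump $F$ and initial point $z$. For any smooth real field $\hat F$ near $F$, choose $t$ near $1$ so that $z$ is null for $\e+t\chi[\hat F]$. Let $I(\hat F)$ be the integral in \eqref{q} for this matrix, taken from $z$ to $\{\ell=\rho\}$. The derivative $I'(F)$ is a distribution supported on the arc, and it annihilates pumps. By Lemma \ref{runge}, it annihilates every $1$-solution $F'$ on the arc, since it depends only on the $1$-jet of $F'$ there.

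Put $c=\chi(\xi,\xi)$. Take $F'=0$ on the arc, with derivative $N_{kl}(\sigma)=\p_kF'_l$ vanishing near the endpoints and satisfying
\begin{equation}\label{N}
N^T\dot x=0,\qquad\te:N=0,\qquad Nc=\lambda(\sigma)\xi .
\end{equation}
The map $N\mapsto(Nc,\te:N)$ takes $\{N^T\dot x=0\}$ onto $\dot x^\perp\times\R$, because $\te$ has rank three. As $\xi\cdot\dot x=0$, the function $\lambda$ can be any test function. Also, a solution of \eqref{N} with $\lambda=0$ at one interior point extends along the arc with $\lambda=0$.

Replacing $F$ by $F+\tau F'$ leaves $A$ unchanged on the arc and adds $\tau\lambda\xi$ to $p_x$. The new bicharacteristic is therefore $(x,k\xi)$, with parameter $d\sigma/k$, where $k=\exp(-\tau\int_0^\sigma\lambda)$. The value of $q$ increases by $\tau\beta^{-1}Y:N$, where $Y_{kl}=\sum_j\chi_{jkl}\p_j\beta$. Hence
\begin{equation}\label{var}
\int\Big(\beta^{-1}\,Y:N+q\int_0^\sigma\lambda\Big)d\sigma=0 .
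\end{equation}

With $\lambda=0$, this gives $Y:N=0$ pointwise. Taking $N=a\otimes(c\times\te a)$ with $a\perp\dot x$, we find
\[
\det(Y^Ta,\ c,\ \te a)=0 .
\]
Fix $x$ and $\xi$, and vary the ray by varying $f$ in the affine plane
\[
\mathcal P_\xi=\{f:(\e+\chi[f])\xi\cdot\xi=0\}.
\]
Since $\xi$ is regular, $f\mapsto A\xi$ is an affine bijection from $\mathcal P_\xi$ to $\xi^\perp$. So $\dot x$ ranges over an open subset of $\xi^\perp$, and the admissible $a$ fill a set with interior. The determinant therefore vanishes for all $a$. As $\xi$ varies, $c$ spans $\R^3$, so $Y^Ta\parallel\te a$ for all $a$. Thus $Y=\vartheta\te$ near $0$, for a smooth function $\vartheta$.

It follows that $Y:N=0$ for all $N$ in \eqref{N}. Since $\lambda$ is arbitrary, \eqref{var} now gives $q=0$ along the ray.

\emph{Step 5: conclusion.} We have $\dv(\chi[F]\nabla\beta)=\dv(\vartheta\te F)=\te\nabla\vartheta\cdot F$. So $q=0$ reads
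\[
\beta^{-1}\big(\dv\e\nabla\beta+\te\nabla\vartheta\cdot f\big)+\omega^2(\beta^2m_2^{-1}-m_1^{-1})A\xi\cdot A\xi=0
\]
for $f$ in an open subset of $\mathcal P_\xi$. As functions of $A\xi\in\xi^\perp$, the first term is affine and the second is a quadratic form. Both must vanish.

The first term vanishes on planes $\mathcal P_\xi$ with different normals, so $\dv\e\nabla\beta=0$ near $0$. Unique continuation from $U\cap W$ gives $\beta=1$. The second term then gives $m_1=m_2$ on their common invariant plane $\xi^\perp$. Thus $\mu_1^{-1}$ and $\mu_2^{-1}$ agree as forms on $\xi^\perp$ for an open set of $\xi$, and $\mu_1=\mu_2$. Together with \eqref{half}, this shows that $0$ is matched. Proposition \ref{local} is proved. \qed

\subsection{End of the proof}\label{end}
The nondegenerate points of $\Omega_1$ form a connected open set $\mathcal N$ that meets $W$. If $\mathcal N\not\subset W$, some ball in $W$ touches $\p W$ at a point of $\mathcal N$. By Proposition \ref{local} that point is matched, so it lies in $W$, which is absurd. Thus $W$ contains $\mathcal N$ and is dense. By Lemma \ref{ext} and continuity every point is matched, and $W=\Omega_1$.

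The first part of the proof of Lemma \ref{ext}, applied to $\Phi^{-1}$, shows that $\Phi(\Omega_1)$ is closed in $\Omega_2$. So $\Phi$ is an isometry of $\Omega_1$ onto $\Omega_2$. It preserves the distance to the boundary and commutes with the gradient flow of that distance. Hence it extends to a smooth diffeomorphism of the closures.

Now remove the bumps and return to the original domains and the original $\Gamma$. We have $\mathfrak m_2=\Phi_*\mathfrak m_1$, and $\Phi$ fixes an open part of $\Gamma$. For any $g\in C_c^\infty(\Gamma)$, the two sides of \eqref{match} solve the same equation and have the same Cauchy data on that part. They are therefore equal. In particular $\Phi$ preserves the support of every such $g$, so $\Phi|_\Gamma=\mathrm{id}$. This proves Theorem \ref{thm2}.

If $\mu_1^\omega$ and $\mu_2^\omega$ are scalar, then $\Phi$ is conformal, hence a M\"obius transformation by Liouville's theorem. It preserves orientation and fixes a piece of surface pointwise, so it is the identity. This proves Corollary \ref{cor}. \qed

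\end{document}
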